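\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\tM}{\widetilde M}
\newcommand{\RP}{\R\mathrm P^1}
\newcommand{\tRP}{\widetilde{\R\mathrm P}{}^1}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dev}{\operatorname{dev}}
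\newcommand{\ev}{\operatorname{ev}}

\title{Kazhdan Symmetric Spaces are not Leaves in Codimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a symmetric space of noncompact type whose isometry group has property (T). We show that no leaf of a $C^2$ codimension one foliation of a closed manifold is bi-Lipschitz to $X$. More generally, no uniformly simply connected leaf is quasi-isometric to $X$. If $X$ is irreducible of higher rank and one leaf is covered by such a manifold, then all leaves are compact. The proof uses quasi-isometric rigidity to apply property (T) to the Liouville cocycle, in the absence of a transverse invariant measure. These are quasi-isometry invariant forms of theorems of Ghys, of Navas, and of Stuck and Zimmer.
\end{abstract}

\maketitle

\section{Introduction}

The realization problem in foliation theory, raised by Sondow and by Sullivan in the seventies, see \cite{sondow} and \cite{sullivan}, asks which open manifolds are leaves of foliations of closed manifolds. A leaf inherits a metric that is well defined up to bi-Lipschitz equivalence, so the problem has a geometric form: which complete Riemannian manifolds are quasi-isometric to leaves? The most general negative result in codimension one is the Theorem of Schweitzer, see \cite{schweitzer}. It says that every open manifold of dimension at least two carries a metric of bounded geometry that is not quasi-isometric, through a diffeomorphism, to any leaf.

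Schweitzer's metrics are obtained by inserting larger and larger balloons, so their geometry keeps changing as one goes to infinity. The obstruction says nothing about symmetric spaces, or about universal covers of closed manifolds, and we know of no non-leaf of this kind in the literature. In this paper we settle the problem in class $C^2$ for every symmetric space with property (T).

Let $X$ be a symmetric space of noncompact type such that $G=\Isom(X)$ has property (T). Equivalently, no factor of $X$ is a real or complex hyperbolic space. We call a Riemannian manifold \emph{uniformly simply connected} if for every $r$ there is $r'$ such that every loop in a ball $B(x,r)$ is null-homotopic in $B(x,r')$. Our main result is the following.

\begin{theorem}\label{main}
Let $\F$ be a $C^2$ codimension one foliation of a closed connected manifold $M$. Then no leaf of $\F$ is both uniformly simply connected and quasi-isometric to $X$. In particular, no leaf is bi-Lipschitz to $X$.
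\end{theorem}

The universal cover of a closed manifold is uniformly simply connected, and this property is preserved by homeomorphisms that are quasi-isometries. Hence we obtain non-leaves in the sense of \cite{attiehurder} and \cite{schweitzer}.

\begin{corollary}\label{covers}
Let $N$ be a closed manifold whose fundamental group is a uniform lattice in $G$. Then no homeomorphism from the universal cover of $N$ onto a leaf of a $C^2$ codimension one foliation of a closed manifold is a quasi-isometry.
\end{corollary}

Such manifolds $N$ exist in every dimension at least four. In higher rank we can also allow the leaf to have a fundamental group, which gives a global stability theorem.

\begin{theorem}\label{stability}
Suppose $X$ is irreducible of rank at least two, and let $\F$ be as in Theorem \ref{main}. If the universal cover of one leaf is uniformly simply connected and quasi-isometric to $X$, then all leaves of $\F$ are compact.
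\end{theorem}

The central tool is the Liouville cocycle. Navas used it, following Reznikov \cite{reznikov}, to show that groups with property (T) act on the circle by $C^2$ diffeomorphisms only through finite groups, see \cite{navas}. Its extensions to cocycles, see \cite{wittezimmer} and \cite{navascocycles} for results of this kind, work over a base with an invariant probability measure. Here there is no group acting, no circle, and no invariant measure. We get the group from the quasi-isometric rigidity theorems of Pansu and of Kleiner and Leeb. We do without the measure by using one of the two variables of the Liouville kernel as the base, see Section \ref{section density}.

The first manifolds that are not homeomorphic to leaves in codimension one are due to Ghys and to Inaba, Nishimori, Takamura and Tsuchiya, see \cite{ghysleaf} and \cite{intt}. In contrast, every open surface is a leaf, see \cite{ccsurface}. Obstructions to realizing a quasi-isometry type were found by Phillips and Sullivan and by Januszkiewicz using characteristic classes, see \cite{phillipssullivan} and \cite{januszkiewicz}, and by Attie and Hurder and by Zeghib using an entropy that counts local shapes, see \cite{attiehurder} and \cite{zeghib}.

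On the side of group actions, Ghys and Burger and Monod proved that $C^1$ actions of lattices in higher rank simple Lie groups on the circle are finite, see \cite{ghys} and \cite{burgermonod}. Deroin and Hurtado extended this to continuous actions, see \cite{dh}. Stuck and Zimmer proved that a locally free, codimension one, $C^2$ action of a higher rank simple Lie group on a closed manifold has compact orbits if it preserves a probability measure, see \cite[Theorem~5.1]{sz}. Arosemena Serrato recently removed the hypothesis on the measure, see \cite{arosemena}.

This last work is the closest to Theorem \ref{stability}. It assumes that all leaves are orbits of a $C^2$ action, whereas we only assume something about the large scale geometry of a single leaf. For groups with finite fundamental group, such as $\SL(n,\R)$ with $n\geq3$, Theorem \ref{stability} contains the compactness of the orbits proved there.

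\begin{remark}
Property (T) cannot be dropped. The hyperbolic plane is a leaf of the weak stable foliation of a geodesic flow. Hyperbolic $3$-space is a leaf in the mapping torus of an element of $\SL(3,\Z)$ with two nonreal eigenvalues off the unit circle. Codimension one is needed as well: $\SL(3,\R)/\SO(3)$ is a leaf of the suspension of the action of a torsion free uniform lattice on the projective plane.

We do not decide whether Theorem \ref{main} holds below class $C^2$, or without uniform simple connectivity. We also do not prove Theorem \ref{stability} when $X$ is reducible or of rank one. In those cases we only show that a counterexample would be minimal and transversely affine, see Propositions \ref{minimal} and \ref{affine}.
\end{remark}

\subsection{Outline of the proof}

Suppose the universal cover of a leaf is uniformly simply connected and quasi-isometric to $X$, and not all leaves are compact. In Section \ref{section minimal} we show that the hypothesis passes to all leaves in the closure of this leaf. Property (T), with the Theorems of Thurston and Duminy, then rules out compact leaves, exceptional minimal sets and transverse invariant measures. So $\F$ is minimal, and the leaf space $\LL$ of the universal cover of $M$ is a one-manifold, possibly not Hausdorff.

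In Section \ref{section density} we build a unitary representation of $G$ on half-densities on $\LL\times\LL$. A fixed point for the Liouville cocycle gives a $\pi_1(M)$-invariant half-density $\kappa$. It is close in $L^2$ to the Liouville kernel near the diagonal, and square integrable away from it, see Proposition \ref{density}.

In Section \ref{section affine} we use a contracting holonomy map and the first property to get a transverse projective structure. The second property then forces $\LL$ to be a line, on which $\pi_1(M)$ acts by affine maps, see Proposition \ref{affine}.

In Section \ref{section end} we show that if this action has finite kernel, then a metabelian group acts coboundedly on $X$, which is impossible. Under the hypotheses of either theorem the kernel is finite, and this finishes the proof.

\tableofcontents

\section{Preliminaries}

\subsection{Quasi-isometries and the geometry of leaves}\label{conventions}

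A map $q$ between metric spaces is a \emph{$C$-quasi-isometry} if its image is $C$-dense and
\[
C^{-1}d(x,y)-C\leq d(q(x),q(y))\leq Cd(x,y)+C
\]
for all $x,y$. A coarse equivalence between geodesic spaces is a quasi-isometry, with a constant that depends only on the control functions.

We fix a smooth structure on $M$ compatible with the $C^2$ atlas of $\F$, and a smooth Riemannian metric. Leaves and their covers carry the induced path metrics. Since $M$ is covered by finitely many foliation boxes, the following bounds hold uniformly in the universal covers of all leaves. Unit balls have volume bounded below. The volume of a ball of radius $r$, and the number of deck transformations moving a given point by at most $r$, are bounded in terms of $r$.

When $\F$ is transversely oriented, we denote by $\psi_s$ the flow of a smooth vector field positively transverse to $\F$.

\subsection{Symmetric spaces with property (T)}

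We give $X$ the metric defined by the Killing form, and fix $o\in X$. The group $G$ is unimodular and has finitely many components. Its identity component $G^0$ is semisimple with trivial center.

\begin{theorem}\cite[Th\'eor\`eme~1]{pansu}\cite[Theorems~1.1.2, 1.1.3]{kl}\label{rigidity}
For every $C$ there is $D$ such that every $C$-quasi-isometry of $X$ is within distance $D$ of an element of $G$. Distinct elements of $G$ are at infinite distance from each other.
\end{theorem}

Thus, if $q,q':E\to X$ are quasi-isometries, there is a unique $g\in G$ such that $q'$ is at bounded distance from $g\circ q$. The bound depends only on the constants of $q$ and $q'$.

\begin{theorem}[Delorme]\cite[Theorem~2.12.4]{bhv}\label{delorme}
Let $\HH$ be a separable orthogonal representation of $G$. Every measurable cocycle $b:G\to\HH$ has the form $b(a)=aw-w$ for some $w\in\HH$.
\end{theorem}

The theorem is usually stated for continuous cocycles. Measurable homomorphisms from $G$ to Polish groups are continuous, so the two statements agree.

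\begin{lemma}\label{metabelian}
No metabelian subgroup of $G$ has a coarsely dense orbit in $X$.
\end{lemma}

\begin{proof}
Suppose there is one. After passing to finite index, it lies in $G^0$. Its Zariski closure in the adjoint algebraic group is metabelian and has a cocompact group of real points. By \cite[Proposition~9.3]{boreltits}, this closure contains the subgroup $AN$ of an Iwasawa decomposition. Hence $N=[AN,AN]$ is abelian. This happens only if $X$ is a product of real hyperbolic spaces.
\end{proof}

The next result is used only for Theorem \ref{stability}.

\begin{theorem}[Fr\k{a}czyk--Gelander]\cite[Theorem~1.1]{fg}\label{fg}
Suppose $X$ is irreducible of rank at least two, and $\Delta\leq G^0$ is discrete of infinite covolume. Then for every $r$ there is a point of $X$ that is moved more than $r$ by every nontrivial element of $\Delta$.
\end{theorem}

\subsection{The Theorems of Thurston and Duminy on minimal sets}

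In the rest of this section $\F$ is a transversely oriented $C^2$ codimension one foliation of a closed connected manifold $M$. The closure of every leaf contains a minimal set. A minimal set is a compact leaf, an exceptional minimal set, or all of $M$.

\begin{theorem}[Thurston]\cite{thurston}\label{thurston}
If $\F$ has a compact leaf $L$ with $H^1(L;\R)=0$, then all leaves are compact.
\end{theorem}

\begin{theorem}[Duminy]\cite{duminy}\label{duminy}
Every exceptional minimal set contains a leaf with infinitely many ends. Any semiproper leaf of it is such a leaf.
\end{theorem}

\subsection{The Theorems of Novikov and Sacksteder}

A \emph{vanishing cycle} is a loop in a leaf, not null-homotopic in that leaf, whose slides to all nearby leaves on one side are loops null-homotopic in their leaves. The following holds in every dimension.

\begin{theorem}[Novikov]\cite{novikov}\cite[Chapter~VII]{cl}\label{novikov}
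If $\F$ has no vanishing cycle, then every leaf is $\pi_1$-injective in $M$, and no closed transversal is null-homotopic.
\end{theorem}

In this case the leaves of the lifted foliation of $\tM$ are the universal covers of the leaves of $\F$. Each of them is closed, separates $\tM$, and meets every transverse arc at most once. So the space $\LL$ of these leaves is a connected, oriented, second countable $C^2$ one-manifold, possibly not Hausdorff, with charts given by transverse arcs.

We also need Sacksteder's Theorem \cite{sacksteder}, in a form that covers minimal foliations.

\begin{theorem}\cite[Th\'eor\`eme~E]{dkn}\cite[Section~1]{dk}\label{sacksteder}
If $\F$ has no transverse invariant measure, then some loop in a leaf has holonomy with derivative different from $1$.
\end{theorem}

Such a holonomy germ is $C^2$ conjugate to its linear part, see \cite[Theorem~3.6.2]{navasbook}.

\section{Limits of leaves and minimality}\label{section minimal}

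Both theorems will be proved by contradiction. We work under the following assumption until Subsection \ref{final}.

\begin{assumption}\label{assumption}
$\F$ is a transversely oriented $C^2$ codimension one foliation of a closed connected manifold $M$, such that:
\begin{enumerate}
\item there is a leaf $L$ whose universal cover is uniformly simply connected and quasi-isometric to $X$;
\item not all leaves of $\F$ are compact.
\end{enumerate}
\end{assumption}

The goal of this section is the following proposition.

\begin{proposition}\label{minimal}
The foliation $\F$ is minimal, has no transverse invariant measure, and has no vanishing cycle. There is $C$ such that the universal cover of every leaf admits a $C$-quasi-isometry to $X$.
\end{proposition}

\subsection{Filling functions}

\begin{definition}
A nondecreasing function $R$ with $R(r)\geq r$ is a \emph{filling function} for a Riemannian manifold if every loop of length at most $r$ is null-homotopic, with fixed base point, through loops of length at most $R(r)$.
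\end{definition}

\begin{lemma}\label{filling}
The universal cover $\widetilde L$ of $L$ has a filling function.
\end{lemma}

\begin{proof}
Using foliation boxes, choose $\epsilon>0$ such that every loop of length at most $9\epsilon$ in a leaf contracts in that leaf through loops of length at most $1$. Take a maximal $\epsilon$-separated subset of $\widetilde L$. Let $Y$ be the simplicial complex whose simplices are its subsets of diameter at most $3\epsilon$, and realize the edges of $Y$ by shortest paths.

A loop of length at most $r$ based at $x$ is homotopic, through loops of bounded length, to an edge loop of bounded length joined to $x$ by a short path. The loop contracts in $B(x,r')$, where $r'$ depends only on $r$. Subdividing this contraction finely, we see that the edge loop contracts in the subcomplex of $Y$ spanned by the vertices in $B(x,r'+\epsilon)$.

The number of these vertices is bounded in terms of $r$. So, up to isomorphism, only finitely many pairs of a complex and an edge loop occur. Hence the edge loop can be contracted by a bounded number of elementary moves. Each move crosses a triangle of perimeter at most $9\epsilon$, and so is realized in $\widetilde L$ through loops of bounded length.
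\end{proof}

\subsection{Comparison of nearby leaves}

\begin{lemma}\label{comparison}
Let $x\in M$ and $x_n=\psi_{s_n}(x)$, with $s_n\to0$. Let $E$ and $E_n$ be the universal covers of the leaves through $x$ and $x_n$, and denote chosen lifts of these points by the same letters. Suppose $R$ is a filling function for all the $E_n$, and fix $r$. Then for large $n$, sliding along $\psi$ defines a $2$-bi-Lipschitz embedding
\[
\varphi_n:B_E(x,r)\to E_n
\]
whose image contains $B_{E_n}(x_n,r/2)$. Furthermore, every loop at $x$ in $E$ of length at most $r$ contracts through loops of length at most $2R(2r)$.
\end{lemma}

\begin{proof}
Let $\ell=2R(8r)+1$. Choose a compact connected domain of $E$ in which all loops of $B_E(x,\ell)$ are null-homotopic. Since $E$ is simply connected, for large $n$ this domain slides to the leaf of $x_n$, by a local diffeomorphism that distorts lengths by a factor at most $2$. By the choice of the domain, the restriction to the ball lifts to a map $\varphi_n:B_E(x,\ell)\to E_n$ with $\varphi_n(x)=x_n$.

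Every path in $E_n$ that starts at $x_n$ and has length less than $\ell/2$ lifts uniquely through $\varphi_n$. The same is then true for homotopies through such paths. This gives the statement on the image. It also gives the statement on loops, by pushing a loop to $E_n$ and lifting its contraction.

Let $p,p'\in B_E(x,r)$. Clearly $d(\varphi_np,\varphi_np')\leq2d(p,p')$. Join $x$ to $p$ and to $p'$ by shortest paths, and join $\varphi_np$ to $\varphi_np'$ by a shortest path $\sigma$. In $E_n$ we obtain a triangle of length at most $8r$. It contracts through loops of length at most $R(8r)<\ell/2$, so it lifts to a loop. Thus $\sigma$ lifts to a path from $p$ to $p'$, and $d(p,p')\leq2d(\varphi_np,\varphi_np')$.
\end{proof}

\begin{corollary}\label{closure}
The universal covers of the leaves in $\overline L$ have a common filling function, and are quasi-isometric to $X$ with a common constant. If $\overline L=M$, then $\F$ has no vanishing cycle.
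\end{corollary}

\begin{proof}
For $x\in\overline L$, apply Lemma \ref{comparison} with $x_n\in L$, which is possible by Lemma \ref{filling}. This gives the common filling function.

Since $X$ is homogeneous, there are quasi-isometries $q_n:E_n\to X$ with a fixed constant and $q_n(x_n)=o$. The maps $q_n\circ\varphi_n$ are defined on balls that exhaust $E$. A subsequence converges on a countable net of $E$. The limit is a quasi-isometric embedding with controlled constant. Its image is coarsely dense, with controlled constant, by the statement on the image of $\varphi_n$.

If $\overline L=M$, then Lemma \ref{comparison} applies to every sequence $s_n\to0$. A loop that is not null-homotopic in its leaf lifts to a path in $E$ with distinct endpoints. Since $\varphi_n$ is injective, its slides to nearby leaves are not null-homotopic loops.
\end{proof}

\subsection{Ends and growth of leaves}

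Let $L'\subseteq\overline L$ be a leaf, $E$ its universal cover, and $q:E\to X$ a quasi-isometry. By Theorem \ref{rigidity} there is a homomorphism
\begin{equation}\label{leaf homomorphism}
\beta_E:\pi_1(L')\to G
\end{equation}
such that $q\circ\gamma$ is at uniformly bounded distance from $\beta_E(\gamma)\circ q$. Denote its image by $\Delta$.

\begin{lemma}\label{ends}
The kernel of $\beta_E$ is finite and $\Delta$ is discrete. If $L'$ is compact, then $H^1(L';\R)=0$. If $L'$ is not compact, then $\Delta$ has infinite covolume, and $L'$ has one end and does not have polynomial growth.
\end{lemma}

\begin{proof}
By Subsection \ref{conventions}, the number of $\gamma$ such that $\beta_E(\gamma)$ moves a given point of $X$ by at most $r$ is bounded in terms of $r$. This gives the first statement. It also shows that the preimages in $\Delta\backslash G$ of the unit balls of $\Delta\backslash X$ have measure between two positive constants. The map $q$ induces a quasi-isometry from $L'$ to $\Delta\backslash X$.

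If $L'$ is compact, then $\Delta$ is a lattice, so it has property (T), and $H^1(L';\R)=0$.

Suppose $L'$ is not compact. Then $\Delta\backslash G$ has infinite measure, so $L^2(\Delta\backslash G)$ has no nonzero invariant vector. If $L'$ had polynomial growth, then the normalized indicator functions of the preimages of a suitable sequence of balls would be almost invariant vectors. This contradicts property (T).

If $L'$ had more than one end, there would be an open set $U\subseteq\Delta\backslash X$ with bounded boundary, such that $U$ and its complement are unbounded. Let $u$ be the indicator function of its preimage in $\Delta\backslash G$. Then $a\mapsto au-u$ is a cocycle with values in $L^2(\Delta\backslash G)$. By Theorem \ref{delorme}, $u$ differs from a constant by a square integrable function. This is absurd, as $u$ takes each of the values $0$ and $1$ on a set of infinite measure.
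\end{proof}

\begin{proof}[Proof of Proposition \ref{minimal}]
Take a minimal set in $\overline L$. It is not a compact leaf, by Lemma \ref{ends}, Theorem \ref{thurston} and Assumption \ref{assumption}. It is not exceptional, by Lemma \ref{ends} and Theorem \ref{duminy}. So it is $M$. Corollary \ref{closure} gives the statements on vanishing cycles and quasi-isometries.

A transverse invariant measure would have full support and no atoms, by minimality. Using it as a transverse coordinate, the holonomy pseudogroup would be generated by finitely many local translations. Its orbits, and hence the leaves, would have polynomial growth, see \cite{plante}. This contradicts Lemma \ref{ends}.
\end{proof}

\section{Construction of invariant half-density}\label{section density}

Set $\Pi=\pi_1(M)$. By Proposition \ref{minimal} and Theorem \ref{novikov}, the leaf space $\LL$ of $\tM$ is a one-manifold on which $\Pi$ acts minimally. The leaves of $\tM$ are quasi-isometric to $X$ with a common constant. We denote by $E_x\in\LL$ the leaf through $x\in\tM$.

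We use real valued measurable half-densities. Their squares are measures, so their $L^2$ norms do not depend on coordinates. For a chart $u:I\to\R$ of $\LL$, the \emph{Liouville kernel} is the half-density
\[
k_u=\frac{|du\,du'|^{1/2}}{|u-u'|}
\]
on $I\times I$. By Taylor's formula, the kernels of two $C^2$ charts differ by a locally bounded half-density. In this section we prove the following.

\begin{proposition}\label{density}
There is a $\Pi$-invariant half-density $\kappa$ on $\LL\times\LL$ with the following property. For every open arc $I\subseteq\LL$ with a $C^2$ chart $u$, every point of $I$ has a neighborhood $I_0\subseteq I$ such that:
\begin{enumerate}
\item\label{near} $\kappa-k_u\in L^2(I_0\times I_0)$;
\item\label{far} $\kappa\in L^2(I_0\times(\LL\setminus I))$.
\end{enumerate}
\end{proposition}

\subsection{A cocycle with values in $G$}

\begin{lemma}\label{cocycle}
There are a Borel cocycle $\beta:\Pi\times\LL\to G$, a Borel map $f:\tM\to X$, and a constant $C$, such that the restriction of $f$ to every leaf is a $C$-quasi-isometry, and
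\[
f(\gamma x)=\beta(\gamma,E_x)f(x)
\]
for all $\gamma\in\Pi$ and $x\in\tM$.
\end{lemma}

\begin{proof}
We first choose, for each $x\in\tM$, a quasi-isometry $q_x:E_x\to X$ that sends $x$ within bounded distance of $o$, with uniform constants. The choice can be made Borel in $x$, as follows.

Lift a finite family of compact transverse arcs whose interiors meet all leaves. This gives countably many arcs, which meet every leaf of $\tM$ in a locally finite, uniformly coarsely dense set. Each arc meets a leaf at most once. So, up to a bounded error, $q_x$ is described by a point of $X^\N$, where we assign $o$ to the arcs that miss $E_x$. For a large fixed constant, the points that satisfy the required inequalities form a nonempty compact set. The inequalities are Borel conditions in $x$ and the point. Hence there is a Borel choice, see \cite[Theorem~18.18]{kechris}. We make this choice on a Borel fundamental domain of $\Pi$, and extend it by $q_{\gamma x}=q_x\circ\gamma^{-1}$.

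For $x,y$ in the same leaf, let $\theta(y,x)\in G$ be the element such that $q_y$ is at bounded distance from $\theta(y,x)\circ q_x$, given by Theorem \ref{rigidity}. The map $\theta$ has a Borel graph, so it is Borel. By uniqueness,
\[
\theta(y',y)\theta(y,x)=\theta(y',x),\qquad\theta(\gamma y,\gamma x)=\theta(y,x).
\]
Choose a Borel section $\sigma:\LL\to\tM$, and set
\[
f(x)=\theta(\sigma(E_x),x)\,o,\qquad\beta(\gamma,E)=\theta(\sigma(\gamma E),\gamma\sigma(E)).
\]
The two identities above give the cocycle identity and the equivariance of $f$. On a leaf $E$, the map $f$ is at uniformly bounded distance from $q_{\sigma(E)}$.
\end{proof}

\subsection{The Liouville kernel along a leaf}

For $x\in\tM$, let $\tau_x(s)\in\LL$ be the leaf through $\psi_s(x)$. This is a $C^2$ parametrization of an arc. Let $\omega_x$ be the density $|ds|$ at the point $E_x=\tau_x(0)$. We define a half-density along $\{E_x\}\times\LL$ by
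\[
k_x=\omega_x^{1/2}\,\frac{|ds|^{1/2}}{|s|}\quad\text{at }(E_x,\tau_x(s)),\ 0<|s|<1,
\]
and by $k_x=0$ elsewhere. Note that $\gamma_*k_x=k_{\gamma x}$.

If $v$ is a half-density along $\{E\}\times\LL$, we denote by $\|v\|_E^2$ the integral of $v^2$ in the second variable. This is a density at the point $E$.

\begin{lemma}\label{distortion}
For every $r$ there is $C_r$ such that, if $x$ and $y$ lie in a leaf $E$ at distance at most $r$, then
\[
\omega_y\leq C_r\,\omega_x,\qquad\|k_x-k_y\|_E^2\leq C_r\,\omega_x.
\]
\end{lemma}

\begin{proof}
The germ $h=\tau_y^{-1}\circ\tau_x$ is the holonomy along a path of length at most $r$. By compactness of $M$, there is $\delta=\delta(r)\in(0,1)$ such that $h$ is defined on $(-\delta,\delta)$ with $|h|<1$, and $h'$, $1/h'$ and $h''$ are bounded there in terms of $r$. We have $\omega_y=h'(0)\omega_x$. On $\tau_x((-\delta,\delta))$, the coefficient of $\omega_x^{1/2}|ds|^{1/2}$ in $k_y$ is
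\[
\frac{\sqrt{h'(0)h'(s)}}{|h(s)|}=\frac1{|s|}+O(1).
\]
Outside this arc, $k_x$ and $k_y$ each have squared norm at most a bounded multiple of $\omega_x$.
\end{proof}

We denote by $\vol$ the measure on $\tM$ given by the product of the leafwise volume and the transverse density $\omega_x$. It is $\Pi$-invariant and has a continuous positive density.

\subsection{The representation of $G$}

Let $Z=\LL\times G$. The group $\Pi$ acts on $Z$ by $\gamma(E,g)=(\gamma E,\beta(\gamma,E)g)$. This commutes with the right action $(E,g)a=(E,ga)$ of $G$. For $z=(E,g)$, set
\[
B_z=\{x\in E:d(f(x),go)\leq3C\}.
\]
By Lemma \ref{cocycle}, $B_z$ contains a unit ball and has bounded diameter, and $B_{\gamma z}=\gamma B_z$. In particular its leafwise volume lies between two positive constants. Let $m_z$ be the leafwise volume on $B_z$, normalized to be a probability measure.

For fixed $x$, the Haar measure of the set of $g$ such that $x\in B_{(E_x,g)}$ is a positive constant independent of $x$. So Fubini's theorem gives, for every Borel function $F\geq0$ on $\tM$,
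\begin{equation}\label{fubini}
\int_Z\left(\int F(x)\,\omega_x\,dm_z(x)\right)dg\;\asymp\;\int_{\tM}F\,d\vol,
\end{equation}
where $\asymp$ denotes equality up to a bounded factor.

Fix a relatively compact Borel fundamental domain $\Phi\subseteq\tM$, and set $\chi(z)=m_z(\Phi)$. Then $\sum_\gamma\chi(\gamma z)=1$ for all $z$.

Call \emph{equivariant family} a measurable assignment, to each $z=(E,g)$, of a half-density $v(z)$ along $\{E\}\times\LL$, with $v(\gamma z)=\gamma_*v(z)$. For such a family, $\|v(z)\|_E^2\,dg$ is a $\Pi$-invariant measure on $Z$. Let $\HH$ be the Hilbert space of equivariant families, up to null sets, such that
\[
\|v\|^2=\int_Z\chi(z)\,\|v(z)\|_E^2\,dg<\infty.
\]

\begin{lemma}
The formula $(av)(z)=v(za)$ defines an orthogonal representation of $G$ on $\HH$.
\end{lemma}

\begin{proof}
Let $\nu$ be a $\Pi$-invariant measure on $Z$, and let $\chi'\geq0$ be another function with $\sum_\gamma\chi'\circ\gamma=1$. Then
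\[
\int\chi\,d\nu=\sum_\gamma\int\chi\cdot(\chi'\circ\gamma)\,d\nu=\sum_\gamma\int(\chi\circ\gamma^{-1})\cdot\chi'\,d\nu=\int\chi'\,d\nu.
\]
Apply this to $\chi'(z)=\chi(za^{-1})$, and use that the Haar measure is right invariant. The representation is measurable, and hence continuous.
\end{proof}

This is Mackey's induction, written with half-densities. It is the half-density in the variable $E$ that takes the place of an invariant measure.

\begin{proof}[Proof of Proposition \ref{density}]
Consider the equivariant family
\[
v_0(z)=\int k_y\,dm_z(y).
\]
It does not belong to $\HH$. Let $a\in G$. The diameter of $B_z\cup B_{za}$ is bounded in terms of $a$. So, by Lemma \ref{distortion} and Minkowski's inequality, there is $C_a$ such that
\begin{equation}\label{average}
\|v_0(za)-k_x\|_E^2\leq C_a\,\omega_x\quad\text{for all }z\in Z\text{ and }x\in B_z.
\end{equation}
Use this for $a$ and for the identity $1$, and integrate over $x\in\Phi$ with respect to $m_z$. We get
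\[
\chi(z)\,\|v_0(za)-v_0(z)\|_E^2\leq2(C_a+C_1)\int_\Phi\omega_x\,dm_z(x).
\]
By (\ref{fubini}), it follows that $av_0-v_0\in\HH$.

By Theorem \ref{delorme}, there is $w\in\HH$ such that $v_0-w$ is $G$-invariant. Then $(v_0-w)(E,g)$ is almost everywhere independent of $g$. So it defines a half-density $\kappa$ on $\LL\times\LL$, which is $\Pi$-invariant because $v_0-w$ is equivariant.

Define a $\Pi$-invariant function $e$ on $\tM$ by $\|\kappa-k_x\|^2_{E_x}=e(x)\,\omega_x$. For almost every $z$ and all $x\in B_z$, inequality (\ref{average}) gives
\[
e(x)\,\omega_x\leq2\|w(z)\|_E^2+2C_1\,\omega_x.
\]
Integrate over $x\in\Phi$ with respect to $m_z$, and then over $Z$. By (\ref{fubini}), $e$ is integrable on $\Phi$, so it is locally integrable on $\tM$. By Lemma \ref{distortion}, the values of $1+e$ at two points of a leaf at distance at most $1$ have bounded ratio. Hence $e$ is integrable along every compact segment of an orbit of $\psi$.

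Fix $x_0\in\tM$, and let $t=\tau_{x_0}^{-1}$ be the corresponding chart. At the point $x=\psi_t(x_0)$ we have $\omega_x=|dt|$. Also $k_x$ equals the Liouville kernel $k_t$ where $|t-t'|<1$, and vanishes elsewhere. So, over the arc $|t|\leq1$ in the first variable and all of $\LL$ in the second, $\kappa$ differs from this truncated kernel by an element of $L^2$.

The truncated kernel is square integrable away from the diagonal, which gives (\ref{far}). Near $(E_{x_0},E_{x_0})$ it differs from $k_u$ by a bounded half-density, which gives (\ref{near}).
\end{proof}

\section{Construction of affine structure on the leaf space}\label{section affine}

The purpose of this section is to prove the following.

\begin{proposition}\label{affine}
There is a diffeomorphism $\LL\to\R$ that conjugates the action of $\Pi$ to an action by orientation preserving affine maps.
\end{proposition}

We first build a projective structure from Proposition \ref{density}(\ref{near}). We then use Proposition \ref{density}(\ref{far}) twice, to show that $\LL$ is Hausdorff and that it does not wrap around the projective line.

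\subsection{The projective structure}

By Proposition \ref{minimal} and Theorem \ref{sacksteder}, some $\gamma_0\in\Pi$ fixes a point $E_0\in\LL$ with derivative $c\in(0,1)$. Choose an arc $I$ around $E_0$, with a $C^2$ chart $u$ in which $\gamma_0$ is the map $u\mapsto cu$. We take $I$ so small that $\kappa-k_u\in L^2(I\times I)$. By minimality, the translates $\gamma I$ cover $\LL$. Set
\[
\Omega=\bigcup_{\gamma\in\Pi}\gamma I\times\gamma I.
\]

\begin{lemma}\label{projective}
There are a homomorphism $\rho:\Pi\to\widetilde{\operatorname{PSL}}(2,\R)$ and an orientation preserving, $\rho$-equivariant local diffeomorphism $\dev:\LL\to\tRP$, such that $\kappa$ equals the pullback of the Liouville kernel of $\RP$ almost everywhere on $\Omega$.
\end{lemma}

\begin{proof}
Both $\kappa$ and $k_u$ are invariant under $\gamma_0$. Hence
\[
\int_{I\times I}(\kappa-k_u)^2=\int_{\gamma_0^nI\times\gamma_0^nI}(\kappa-k_u)^2\longrightarrow0,
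\]
and $\kappa=k_u$ almost everywhere on $I\times I$.

Since $\kappa$ is $\Pi$-invariant, the transition maps between the charts $u\circ\gamma^{-1}$ preserve the Liouville kernel. The integral of $k_u^2$ over a product of two disjoint intervals is the logarithm of the cross ratio of their endpoints. So the transition maps preserve cross ratios, and are locally projective. We obtain a $\Pi$-invariant transverse projective structure on $\tM$. As $\tM$ is simply connected, this structure has a developing map, and this map is constant on leaves.
\end{proof}

The following lemma is the form in which we use the integrability of $\kappa$ away from the diagonal.

\begin{lemma}\label{corner}
Let $J,J'\subseteq\LL$ be open arcs with $J\times J'\subseteq\Omega$. Suppose that, in some projective coordinate of $\RP$, $\dev$ maps $J$ and $J'$ diffeomorphically onto the two components of $(-\epsilon,\epsilon)\setminus\{0\}$. If the end of $J$ corresponding to $0$ converges to a point $E\in\LL$, then every open arc around $E$ meets $J'$.
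\end{lemma}

\begin{proof}
Otherwise, by Proposition \ref{density}(\ref{far}), $\kappa\in L^2(I_0\times J')$ for some neighborhood $I_0$ of $E$. By Lemma \ref{projective}, for some $\delta>0$ the integral of $\kappa^2$ over $(I_0\cap J)\times J'$ is at least
\[
\int_0^\delta\int_0^\epsilon\frac{ds\,ds'}{(s+s')^2}=\infty.\qedhere
\]
\end{proof}

\subsection{$\LL$ is a line}

\begin{lemma}\label{hausdorff}
The leaf space $\LL$ is Hausdorff.
\end{lemma}

\begin{proof}
Suppose $E_1\neq E_2$ do not have disjoint neighborhoods. Then $\dev(E_1)=\dev(E_2)$. Take a projective coordinate centered at this point. Use it, through $\dev$, to parametrize small arcs $I_1\ni E_1$ and $I_2\ni E_2$ by $(-\epsilon,\epsilon)$. We may assume that $I_2$ lies in a translate of $I$, and that both arcs come from transverse arcs in $\tM$.

The set of $s$ such that $I_1(s)=I_2(s)$ is open, does not contain $0$, and accumulates at $0$. We claim it is an interval. Let $s<s'$ belong to it, and let $s<t<s'$. The leaf $I_1(t)$ separates the leaves $I_1(s)$ and $I_1(s')$ in $\tM$. So it meets the second transverse arc, necessarily at the parameter $t$. This proves the claim.

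After shrinking $\epsilon$, the arcs $I_1$ and $I_2$ therefore share exactly one of their open halves, say $J$. Let $J'$ be the other open half of $I_2$. Then $J\times J'\subseteq I_2\times I_2\subseteq\Omega$, the arc $J$ converges to $E_1$, and $I_1$ misses $J'$. This contradicts Lemma \ref{corner}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{affine}]
By Lemma \ref{hausdorff}, $\dev$ identifies $\LL$ with an open interval of $\tRP$. Let $\zeta$ be the positive generator of the deck group of $\tRP\to\RP$. It commutes with $\rho(\Pi)$.

Suppose some $y\in\LL$ has $\zeta y\in\LL$. The sets $\LL\cap\zeta\LL$ and $\LL\cap\zeta^{-1}\LL$ are then nonempty, open and invariant. By minimality both equal $\LL$, so $\LL=\tRP$. The element $\rho(\gamma_0)$ is a lift with fixed points of a hyperbolic element. So the basin of attraction of $E_0$ is an interval $(y_0,\zeta y_0)$, where $y_0$ lies over the repelling fixed point. Any two points of the basin are sent into $I$ by a power of $\gamma_0$, so $(y_0,\zeta y_0)^2\subseteq\Omega$. Let $J$ be a short arc to the right of $y_0$, and $J'$ a short arc to the left of $\zeta y_0$. They project to the two sides of one point of $\RP$, and a small arc around $y_0$ misses $J'$. This contradicts Lemma \ref{corner}.

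Hence $\LL$ projects injectively onto a proper open arc of $\RP$. The endpoints of this arc are fixed by $\Pi$. Place one of them at infinity. Then $\Pi$ acts by affine maps, and $\LL$ is either $\R$ or a half-line. In the second case $\Pi$ would act by homotheties centered at the endpoint, and $\gamma_0$ could not have a hyperbolic fixed point in $\LL$. Therefore $\LL=\R$.
\end{proof}

\section{Geometry of the leaves of the affine foliation}\label{section end}

From now on we identify $\LL$ with $\R$. Let $\Gamma\leq\Aff^+(\R)$ be the image of $\Pi$, and $\Lambda\leq\Pi$ the kernel of the action. Then $\Lambda$ preserves every leaf of $\tM$. We show that $\Lambda$ can be neither finite nor, in higher rank, infinite.

\begin{proposition}\label{infinite kernel}
The group $\Lambda$ is infinite.
\end{proposition}

\begin{proposition}\label{finite kernel}
If $X$ is irreducible of rank at least two, then $\Lambda$ is finite.
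\end{proposition}

\subsection{Leaves as subsets of $\Gamma$}

We give $\Gamma$ a left invariant word metric. For a compact interval $I\subseteq\R$, set
\[
S_I=\{\gamma\in\Gamma:\gamma^{-1}(0)\in I\}.
\]
The first part of the next lemma is a familiar property of foliations whose leaf space is a line.

\begin{lemma}\label{slab}
\begin{enumerate}
\item\label{proper} For every $r$ there is $r'$ such that two points of a leaf of $\tM$ at distance at most $r$ in $\tM$ are at distance at most $r'$ in the leaf.
\item\label{slab item} Suppose $\Lambda$ is finite. For all large $I$, the sets $S_I$ are at finite Hausdorff distance from each other, and are coarsely equivalent to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\LL$ is Hausdorff, the set of pairs $(x,y)$ with $x\in\overline\Phi$, $E_x=E_y$ and $d(x,y)\leq r$ is compact. A leafwise path from $x$ to $y$ slides to nearby leaves. So the leafwise distance is locally bounded on this set, and hence bounded. This proves (\ref{proper}).

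Let $E$ be the leaf corresponding to $0\in\R$. By (\ref{proper}), $E$ with the metric restricted from $\tM$ is coarsely equivalent to $X$. Let $K\subseteq\tM$ be any compact connected set containing $\Phi$, and let $I$ be its image in $\R$. For $x_0\in K$, the leaf $E$ is at finite Hausdorff distance from the set of points $\gamma x_0$ such that $\gamma K$ meets $E$. This last condition says that $\gamma^{-1}(0)\in I$. The orbit map $\Pi\to\tM$ and the projection $\Pi\to\Gamma$ are coarse equivalences, and $K$ can be taken arbitrarily large, so (\ref{slab item}) follows.
\end{proof}

Let $V\leq\Gamma$ be the subgroup of translations, and $Q=\Gamma/V$, which is abelian. We have $V\neq0$, for otherwise $\Gamma$ would be abelian and would fix the fixed point of $\gamma_0$. Set $V_\R=V\otimes\R$. Let $\ev:V_\R\to\R$ be the linear extension of the inclusion $V\subseteq\R$. It is onto.

\begin{lemma}\label{rank}
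If $\Lambda$ is finite, then $V_\R$ is finite dimensional.
\end{lemma}

\begin{proof}
Suppose $\Z^n\leq V$, with $n\geq1$. The elements of $\Z^n$ within a large fixed distance of the hyperplane $\ker(\ev)\cap(\Z^n\otimes\R)$ form a set coarsely equivalent to $\R^{n-1}$. This set lies in $S_I$ for large $I$, and $\Z^n\to\Gamma$ is a coarse embedding. By Lemma \ref{slab}, $\R^{n-1}$ coarsely embeds in $X$. So $n-1$ is at most the asymptotic dimension of $X$, which is finite, see \cite{bd}.
\end{proof}

\subsection{Construction of metabelian group}

The set $S_I$ is not a subgroup. We replace it with a homogeneous space, using the standard real and non-archimedean completions of a group of finite rank.

\begin{lemma}\label{homogeneous}
Suppose $\Lambda$ is finite. Then $X$ is coarsely equivalent to a metric space on which a metabelian group acts transitively by isometries.
\end{lemma}

\begin{proof}
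The action of $\Gamma$ on $V$ by conjugation extends linearly to $V_\R$. Set
\[
H=(V_\R\rtimes\Gamma)/\{(-v,v):v\in V\}.
\]
This group contains $\Gamma$ and the normal subgroup $V_\R$, with $H/V_\R=Q$. So it is metabelian. By Lemma \ref{rank}, it is a Lie group with identity component $V_\R$, and we give it a proper left invariant metric. The action of $\Gamma$ on $\R$ extends to $H$, where $w\in V_\R$ acts as the translation by $\ev(w)$.

Let $V_0\leq V$ be a free abelian subgroup of maximal rank. It is a lattice in $V_\R$, and all its conjugates in $\Gamma$ are commensurable with it. So the graph with vertex set $\Gamma/V_0$, and edges joining $\gamma V_0$ to $\gamma sV_0$ for $s$ in a finite generating set, is connected and locally finite. The group $\Gamma$ acts on it by isometries. Consider
\[
\Sigma=\{(h,\gamma V_0)\in H\times\Gamma/V_0:h\text{ and }\gamma\text{ have the same image in }Q\},
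\]
with the sum of the two metrics. The diagonal action of $\Gamma$ on $\Sigma$ is isometric. It is metrically proper because $V_0$ is discrete in $V_\R$, and cobounded because $V_0$ is cocompact in $V_\R$. Therefore $j(\gamma)=(\gamma,\gamma V_0)$ is a coarse equivalence from $\Gamma$ to $\Sigma$.

Set $\Sigma_0=\{(h,\gamma V_0)\in\Sigma:h(0)=0\}$. We claim that, for large $I$, $j(S_I)$ is at finite Hausdorff distance from $\Sigma_0$.

If $\gamma\in S_I$, choose $w$ in a fixed compact subset of $V_\R$ with $\ev(w)=\gamma^{-1}(0)$. Then $(\gamma w,\gamma V_0)$ lies in $\Sigma_0$, at bounded distance from $j(\gamma)$. Conversely, let $(h,\gamma V_0)\in\Sigma_0$. Write $h=\gamma vw$, with $v\in V_0$ and $w$ in a fixed compact subset of $V_\R$. Then $(\gamma v)^{-1}(0)=\ev(w)$, so $\gamma v\in S_I$ if $I$ is large. Also $j(\gamma v)$ is at bounded distance from $(h,\gamma V_0)$. This proves the claim.

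By Lemma \ref{slab}, $\Sigma_0$ is coarsely equivalent to $X$. The group
\[
H_0=\{(h,\gamma)\in H\times\Gamma:h\text{ and }\gamma\text{ have the same image in }Q,\ h(0)=0\}
\]
is metabelian, and acts transitively on $\Sigma_0$ by isometries.
\end{proof}

\begin{proof}[Proof of Proposition \ref{infinite kernel}]
Suppose $\Lambda$ is finite. Conjugate the action given by Lemma \ref{homogeneous} by a coarse equivalence to $X$. The elements of $H_0$ become coarse equivalences of $X$ with common control functions, and so quasi-isometries with a common constant. By Theorem \ref{rigidity}, each of them is at uniformly bounded distance from a unique element of $G$. This defines a homomorphism $H_0\to G$. Its image is metabelian, and has a coarsely dense orbit because $H_0$ is transitive on $\Sigma_0$. This contradicts Lemma \ref{metabelian}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite kernel}]
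Suppose $\Lambda$ is infinite. Fix a leaf $E$ of $\tM$, lying over a leaf $L'$ of $\F$. We have $\Lambda\leq\pi_1(L')$. Let $\beta_E$ be as in (\ref{leaf homomorphism}), and set $\Delta_0=\beta_E(\Lambda)\cap G^0$. Choose a finite set $F\subseteq\Lambda$ with more than $|\ker\beta_E|\cdot[G:G^0]$ elements.

By Lemma \ref{slab}(\ref{proper}), the elements of $F$ move each point of $\Phi$ a bounded distance in its leaf. Since $\Lambda$ is normal in $\Pi$, the set $\gamma F\gamma^{-1}\subseteq\Lambda$ does the same on $\gamma\Phi$, with the same bound. So there is $r$ such that, for every $p\in X$, at least $|F|$ elements $\lambda\in\Lambda$ satisfy $d(\beta_E(\lambda)p,p)\leq r$. By the choice of $F$, two of them have distinct images in the same coset of $G^0$. Thus every point of $X$ is moved at most $2r$ by a nontrivial element of $\Delta_0$.

By Theorem \ref{fg}, $\Delta_0$ has finite covolume. Then so does $\beta_E(\pi_1(L'))$, and $L'$ is compact by Lemma \ref{ends}. This contradicts the minimality of $\F$.
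\end{proof}

\subsection{End of the proofs}\label{final}

We now drop Assumption \ref{assumption}. Passing to a double cover of $M$ does not change the universal covers of the leaves, the simply connected leaves, or whether all leaves are compact. So we may suppose that $\F$ is transversely oriented.

\begin{proof}[Proof of Theorem \ref{stability}]
If not all leaves are compact, then Assumption \ref{assumption} holds. Propositions \ref{infinite kernel} and \ref{finite kernel} then contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose a leaf $L$ is uniformly simply connected and quasi-isometric to $X$. Then $L$ is its own universal cover and is not compact, so Assumption \ref{assumption} holds. The group $\Lambda$ preserves a leaf of $\tM$ lying over $L$, and the stabilizer of this leaf in $\Pi$ is $\pi_1(L)$, which is trivial. Therefore $\Lambda$ is trivial, which contradicts Proposition \ref{infinite kernel}.
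\end{proof}

\begin{thebibliography}{INTT85}

\bibitem[AS26]{arosemena} C. Arosemena Serrato, \emph{Classification of codimension one actions of higher rank simple Lie groups}, arXiv:2611.36972.

\bibitem[AH96]{attiehurder} O. Attie and S. Hurder, \emph{Manifolds which cannot be leaves of foliations}, Topology 35 (1996).

\bibitem[BHV08]{bhv} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BD08]{bd} G. Bell and A. Dranishnikov, \emph{Asymptotic dimension}, Topology Appl. 155 (2008).

\bibitem[BT65]{boreltits} A. Borel and J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965).

\bibitem[BM99]{burgermonod} M. Burger and N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. 1 (1999).

\bibitem[CL85]{cl} C. Camacho and A. Lins Neto, \emph{Geometric theory of foliations}, Birkh\"auser, 1985.

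\bibitem[CC87]{ccsurface} J. Cantwell and L. Conlon, \emph{Every surface is a leaf}, Topology 26 (1987).

\bibitem[CC02]{duminy} J. Cantwell and L. Conlon, \emph{Endsets of exceptional leaves; a theorem of G. Duminy}, in Foliations: geometry and dynamics (Warsaw, 2000), World Scientific, 2002.

\bibitem[DH20]{dh} B. Deroin and S. Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem[DK07]{dk} B. Deroin and V. Kleptsyn, \emph{Random conformal dynamical systems}, Geom. Funct. Anal. 17 (2007).

\bibitem[DKN07]{dkn} B. Deroin, V. Kleptsyn and A. Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007).

\bibitem[FG23]{fg} M. Fr\k{a}czyk and T. Gelander, \emph{Infinite volume and infinite injectivity radius}, Ann. of Math. 197 (2023).

\bibitem[Ghy85]{ghysleaf} \'E. Ghys, \emph{Une vari\'et\'e qui n'est pas une feuille}, Topology 24 (1985).

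\bibitem[Ghy99]{ghys} \'E. Ghys, \emph{Actions de r\'eseaux sur le cercle}, Invent. Math. 137 (1999).

\bibitem[INTT85]{intt} T. Inaba, T. Nishimori, M. Takamura and N. Tsuchiya, \emph{Open manifolds which are non-realizable as leaves}, Kodai Math. J. 8 (1985).

\bibitem[Jan84]{januszkiewicz} T. Januszkiewicz, \emph{Characteristic invariants of noncompact Riemannian manifolds}, Topology 23 (1984).

\bibitem[Kec95]{kechris} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[KL97]{kl} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

\bibitem[Nav02]{navas} A. Navas, \emph{Actions de groupes de Kazhdan sur le cercle}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[Nav06]{navascocycles} A. Navas, \emph{Reduction of cocycles and groups of diffeomorphisms of the circle}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006).

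\bibitem[Nav11]{navasbook} A. Navas, \emph{Groups of circle diffeomorphisms}, University of Chicago Press, 2011.

\bibitem[Nov65]{novikov} S. P. Novikov, \emph{Topology of foliations}, Trans. Moscow Math. Soc. 14 (1965).

\bibitem[Pan89]{pansu} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[PS81]{phillipssullivan} A. Phillips and D. Sullivan, \emph{Geometry of leaves}, Topology 20 (1981).

\bibitem[Pla75]{plante} J. Plante, \emph{Foliations with measure preserving holonomy}, Ann. of Math. 102 (1975).

\bibitem[Rez00]{reznikov} A. Reznikov, \emph{Analytic topology of groups, actions, strings and varieties}, preprint, 2000.

\bibitem[Sac65]{sacksteder} R. Sacksteder, \emph{Foliations and pseudogroups}, Amer. J. Math. 87 (1965).

\bibitem[Sch11]{schweitzer} P. A. Schweitzer, \emph{Riemannian manifolds not quasi-isometric to leaves in codimension one foliations}, Ann. Inst. Fourier 61 (2011).

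\bibitem[Son75]{sondow} J. Sondow, \emph{When is a manifold a leaf of some foliation?}, Bull. Amer. Math. Soc. 81 (1975).

\bibitem[SZ94]{sz} G. Stuck and R. Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Ann. of Math. 139 (1994).

\bibitem[Sul75]{sullivan} D. Sullivan, \emph{Inside and outside manifolds}, Proceedings of the International Congress of Mathematicians (Vancouver, 1974), 1975.

\bibitem[Thu74]{thurston} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974).

\bibitem[WZ01]{wittezimmer} D. Witte and R. Zimmer, \emph{Actions of semisimple Lie groups on circle bundles}, Geom. Dedicata 87 (2001).

\bibitem[Zeg94]{zeghib} A. Zeghib, \emph{An example of a 2-dimensional no leaf}, in Geometric study of foliations (Tokyo, 1993), World Scientific, 1994.

\end{thebibliography}

\end{document}
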